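\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\bh}{\mathbf h}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

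\begin{document}
\title[Bloch Varieties of Photonic Crystals]{Reducible Bloch Varieties of Photonic Crystals and Layered Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Maxwell system in a smooth periodic dielectric medium. Modulo the dual lattice, its Bloch variety has at most two irreducible components. We show that it has two precisely when the medium is layered, with the possible exception of media whose refractive index is a finite sum of one-dimensional profiles with three coplanar directions. Examples include all periodic arrays of disjoint smooth inclusions, all separable refractive indices, and the honeycomb medium.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and Main Theorem}
Time-harmonic light in a nonmagnetic photonic crystal obeys
\begin{equation}\label{eq:maxwell}
\curl E=i\omega H,\qquad \curl H=-i\omega\eps E,
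\end{equation}
where the permittivity $\eps\in C^\infty(\R^3)$ is positive and periodic with respect to a lattice $\Gamma$. Call the medium \emph{layered} if $\eps$ is a nonconstant function of a single linear coordinate. In that case \eqref{eq:maxwell} splits into scalar equations for the TE and TM polarizations, and the dispersion relation splits accordingly. We ask whether it can split in any other medium.

Let $n=\sqrt\eps$ be the refractive index and $\Gamma^*=\{c:c\cdot\Gamma\subset2\pi\Z\}$ the dual lattice. Denote by $\cL$ the set of lines $\R c$, where $c\in\Gamma^*\setminus\{0\}$ and $\widehat n(c)\ne0$. Thus the medium is layered exactly when $\#\cL=1$. We use the following assumption.
\begin{enumerate}
\item[($A$)] Either $\cL$ is infinite, or no three lines of $\cL$ are coplanar.
\end{enumerate}

\begin{theorem}\label{t:main}
The Bloch variety of \eqref{eq:maxwell} has at most two irreducible components modulo periodicity. Under Assumption~{\rm($A$)}, it has two if and only if the medium is layered.
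\end{theorem}

\begin{remark}
Some comments are in order.
\begin{enumerate}
\item No smallness, symmetry, or genericity is required, and $\Gamma$ is arbitrary.
\item The classification is not quite complete. If $\cL$ is finite and contains three coplanar lines, we obtain only the bound of two components and a sufficient condition for irreducibility, Theorem~\ref{t:general}(c). We know of no reducible example in this class.
\item The proof sends the quasimomentum to infinity orthogonally to a vector of $\Gamma^*$, which leaves a $2\times2$ Hill operator. Reducibility forces this operator to commute with a differential operator that is polynomial in the frequency. When $\cL$ is finite, the top-degree component of that polynomial gives one linear relation for each line of $\cL$. These relations are incompatible unless $\#\cL=1$.
\end{enumerate}
\end{remark}

Here are three families of examples. The last one violates ($A$), but it is covered by Theorem~\ref{t:general}.

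\begin{coro}\label{c:incl}
Suppose $\eps$ is constant outside the $\Gamma$-translates of a compact set, and these translates are disjoint. Then the Bloch variety is irreducible modulo periodicity.
\end{coro}

\begin{coro}\label{c:sep}
If $n=n_1(x_1)+n_2(x_2)+n_3(x_3)$ and at least two terms are nonconstant, then the Bloch variety is irreducible modulo periodicity.
\end{coro}

\begin{coro}\label{c:honey}
Let $b_1,b_2,b_3\in\Gamma^*\setminus\{0\}$ have equal length and sum zero. If $n=n_0+t\sum_j\cos(b_j\cdot x)>0$, then the Bloch variety is irreducible modulo periodicity.
\end{coro}

\subsection{Definitions and Context}

\begin{definition}
The \emph{Bloch variety} $B$ consists of all $(k,\omega)\in\C^3\times(\C\setminus\{0\})$ for which \eqref{eq:maxwell} has a nonzero solution with $e^{-ik\cdot x}(E,H)$ periodic. Its \emph{components modulo periodicity} are the irreducible components of $B/\Gamma^*$. If there is only one, $B$ is \emph{irreducible modulo periodicity}.
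\end{definition}

Irreducibility implies that any piece of any band function determines the whole dispersion relation by analytic continuation. Kuchment conjectured it for scalar second-order elliptic operators \cite[Conjecture 5.17]{Ku16}. Kn\"orrer and Trubowitz \cite{KT} proved it for planar Schr\"odinger operators, and B\"attig, Kn\"orrer and Trubowitz \cite{BKT} treated Fermi varieties of separable potentials in dimension three. For discrete operators, see \cite{Liu,FL}. For the Maxwell system, Morame \cite{Mo} proved that flat bands do not occur; see also the survey \cite{Ku01}. We are not aware of a published result that counts the components of its Bloch variety. Layered media show that the scalar conjecture cannot be transferred unchanged.

Several ideas used below are borrowed. Large imaginary quasimomenta go back to Thomas \cite{Th}. Counting components at infinity, where averaged one-dimensional operators appear, is the approach of \cite{KT,BKT}. The reduction of \eqref{eq:maxwell} to a matrix Schr\"odinger equation appears in \cite{CP,Mo}. We detect components through the growth of their Ronkin functions (see \cite{PR}), and Lemma~\ref{l:closed} is a matrix version of a classical argument from finite-gap theory (compare \cite{Ho}).

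Section~\ref{s:main} formulates a result on matrix Schr\"odinger operators. It is proved in Section~\ref{s:proof}, using the lemmas of Section~\ref{s:lemmas}. Section~\ref{s:floquet} relates it to \eqref{eq:maxwell}, and Section~\ref{s:examples} deduces Theorem~\ref{t:main} and the corollaries.

\section{Main Result}\label{s:main}

Write $\av{\cdot}$ for the mean of a periodic function, $D=-i\nabla$, and $k^2=k\cdot k$ for $k\in\C^3$. Until Section~\ref{s:examples}, $\eps$ is nonconstant. Put
\[
q=\frac{\Delta n}{n},\qquad a=\av q=\av{|\nabla\log n|^2}>0 .
\]
For $\kappa>0$ consider the real symmetric $6\times6$ potential
\begin{equation}\label{eq:V}
V=\begin{pmatrix} q+\kappa^2\eps-2\nabla^2\log n& 2\kappa\,\nabla n\times\\ -2\kappa\,\nabla n\times&\kappa^2\eps\end{pmatrix},
\end{equation}
where $\nabla^2$ is the Hessian. Let $\cH(k)=(D+k)^2+V$ act in $L^2(\R^3/\Gamma;\C^6)$. The regularized determinant
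\[
\cD(k)={\det}_4\big(\cH(k)(1-\Delta)^{-1}\big)
\]
is entire and vanishes exactly where $\cH(k)$ is not invertible.

\begin{definition}
A \emph{double hypersurface} is a $\Gamma^*$-periodic analytic hypersurface $F\subset\C^3$, possibly empty, such that $F\cap\R^3=\emptyset$, $F$ is invariant under $k\mapsto-\bar k$, and $\cD=0$, $\nabla\cD=0$ on $F$.
\end{definition}

Given a primitive vector $b\in\Gamma^*$ and a periodic function $g$, set
\[
g_b(x)=\sum_{j\in\Z}\widehat g(jb)e^{ijb\cdot x}.
\]
This is the average of $g$ over the planes orthogonal to $b$.

\begin{theorem}\label{t:general}
For each $\kappa>0$, let $F_\kappa$ be a double hypersurface.
\begin{enumerate}
\item[(a)] $F_\kappa/\Gamma^*$ has at most two irreducible components.
\item[(b)] If $\cL$ is infinite, it has at most one.
\item[(c)] Suppose that, for some $b$ and some $C\in\R$, the function $\psi=n_b+C$ is nonconstant, $\eps_b-\psi^2$ is constant, and $\av{q\psi}\ne0$. Then $F_\kappa/\Gamma^*$ has at most one component for all but countably many $\kappa$.
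\end{enumerate}
\end{theorem}

\begin{remark}\label{r:notation}
The following notation is used throughout.
\begin{enumerate}
\item $\sigma_c=(k+c)^2$ for $c\in\Gamma^*$.
\item $A=\av V$. Its eigenvalues are $a_1=\kappa^2\av\eps$ and $a_2=a_1+a$, each of multiplicity three.
\item For primitive $b$, let $L=|b|$ and $\ell=2\pi/L$. A \emph{frame} for $b$ is an orthonormal basis $e_1,e_2,e_3=b/L$, together with $\theta\in(0,1]$, such that
\begin{equation}\label{eq:dioph}
|c_1|\,|c_\perp|\ge\theta\quad\text{for all }c\in\Gamma^*\setminus\Z b.
\end{equation}
Coordinates refer to this basis, and $c_\perp=(c_1,c_2)$.
\item $\bh(p)=(D_3+p)^2+V_b$ acts in $L^2(\R/\ell\Z;\C^6)$. The averaged operator $\cH_b(k)=(D+k)^2+V_b$ is the direct sum of the \emph{rows}
\[
X_c+\bh(k_3+c_3),\qquad X_c=(k_1+c_1)^2+(k_2+c_2)^2,\qquad c\in\Gamma^*/\Z b.
\]
\item In the basis $e_1\pm ie_2$, $e_3$ of $\C^3$, and after a change of phases, $\bh(p)$ is the direct sum of two scalar Hill operators and two copies of
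\begin{equation}\label{eq:U}
h(p)=(D_3+p)^2+U,\qquad U=\begin{pmatrix}q_b+\kappa^2\eps_b&2\kappa n_b'\\ 2\kappa n_b'&\kappa^2\eps_b\end{pmatrix}.
\end{equation}
The scalar potentials have means $a_2$ and $a_1$, and $\av U=\diag(a_2,a_1)$.
\end{enumerate}
\end{remark}

\section{Technical Lemmas}\label{s:lemmas}

\begin{lemma}\label{l:frames}
For every primitive $b$ and every unit vector $e\perp b$, there is a frame with $|e_1-e|\le C/L$ and $\theta\ge C^{-1}L^{-4}$, where $C$ depends only on $\Gamma$.
\end{lemma}

\begin{proof}
The planar lattice $\Gamma\cap b^\perp$ has covolume $O(L)$, so it has a basis of vectors of length $O(L)$. Choose $\gamma'$ in this lattice within $O(L)$ of $C_0L^2e$, with $C_0$ large, and a basis vector $\gamma''$ not parallel to $\gamma'$. Let $e_1$ be the direction of $\gamma=\gamma'+\sqrt2\gamma''$. For $c\notin\Z b$ we have $c\cdot\gamma=2\pi(j'+\sqrt2j'')$ with integers $j',j''=O(L^2|c_\perp|)$, not both zero. Since $|j'^2-2j''^2|\ge1$, we get $|c\cdot\gamma|\ge C^{-1}L^{-2}|c_\perp|^{-1}$. Finally, $|\gamma|=O(L^2)$.
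\end{proof}

\begin{lemma}\label{l:average}
Fix a frame and $M>0$. Let $\im k=\tau e_1+\nu e_3$, where $|\nu|\le1$ and $\tau$ is sufficiently large. If $\|\cH_b(k)^{-1}\|\le M$, then $\cH_b(k)+t(V-V_b)$ is invertible for all $t\in[0,1]$.
\end{lemma}

\begin{proof}
Let $G$ be the Fourier multiplier $(1+|\sigma_c|)^{-1/2}$. Since $|\sigma_{c+d}-\sigma_c|\ge2|\tau d_1+\nu d_3|$,
\[
\|G(V-V_b)G\|\le\sum_{d\notin\Z b}\|\widehat V(d)\|\,(1+2|\tau d_1+\nu d_3|)^{-1/2}.
\]
The right side tends to zero as $\tau\to\infty$, uniformly in $\nu$. The operators $G^{-2}\cH_b^{-1}$ and $\cH_b^{-1}G^{-2}$ are bounded in terms of $M$ and $\|V\|_\infty$. By interpolation, so is $G^{-1}\cH_b^{-1}G^{-1}$. A Neumann series finishes the proof.
\end{proof}

\begin{lemma}\label{l:row}
Given $b$ and $\delta>0$, there is $K\ge0$ with the following property. Suppose $|X|\ge K$, $|\im p|\le1$, and
\[
d_j:=\dist\big(X+(p+jL)^2,\{-a_1,-a_2\}\big)\ge\delta\quad\text{for all }j\in\Z.
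\]
Then $X+(D_3+p)^2+A+t(V_b-A)$ has an inverse of norm at most $2/\delta$ for all $t\in[0,1]$. One may take $K=0$ if
\begin{equation}\label{eq:small}
\sum_{j\ne0}\|\widehat V(jb)\|\le\delta/2.
\end{equation}
\end{lemma}

\begin{proof}
By a Neumann series with weights $d_j^{-1/2}$, it suffices that
\[
\sum_{l\ne0}\|\widehat V(lb)\|\sup_j(d_jd_{j+l})^{-1/2}\le\tfrac12 .
\]
Each supremum is at most $1/\delta$, which settles the case \eqref{eq:small}. For fixed $l\ne0$, a bound on both $d_j$ and $d_{j+l}$ bounds $p+jL$, and hence $X$. So each supremum tends to zero as $|X|\to\infty$, and dominated convergence applies.
\end{proof}

\begin{lemma}\label{l:thomas}
Use orthonormal coordinates whose third axis is parallel to a nonzero vector of $\Gamma$. Let $z\in\C$ and $M>0$. For all large $\tau$ there is $(x_1,x_2)\in\R^2$ such that $k=(x_1+i\tau,x_2,z)$ satisfies $|\sigma_c|>M$ for every $c\in\Gamma^*$.
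\end{lemma}

\begin{proof}
The values of $c_3$ form a progression $\eta\Z$, and each level set of $c_3$ is a coset of a planar lattice $\Lambda$. Hence the set of bad points in $\R^2/\Lambda$ has measure at most
\[
\sum_{j\in\Z}\big|\{(x_1,x_2)\in\R^2:|(x_1+i\tau)^2+x_2^2+(z+j\eta)^2|\le M\}\big|.
\]
Only $j=O(\tau)$ contribute. The imaginary part confines $x_1$ to an interval of length $M/\tau$ on which $x_1=O(1)$. The real part then gives $x_2^2=T_j+O(1)$, where $T_j=\tau^2-(\re z+j\eta)^2$. The sum is therefore at most $C\tau^{-1}\sum_{j=O(\tau)}(1+|T_j|)^{-1/2}=O(1/\tau)$.
\end{proof}

The last two lemmas concern the equation $-\varphi''+U\varphi=\lambda\varphi$ on $\R$, with $U$ as in \eqref{eq:U}. For $2\times2$ matrix functions $\alpha,\beta$, the map $\varphi\mapsto\alpha\varphi+\beta\varphi'$ preserves its solutions if and only if
\begin{equation}\label{eq:sym}
2\alpha'+\beta''=[U,\beta],\qquad \alpha''+2\beta'(U-\lambda)+\beta U'=[U,\alpha].
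\end{equation}

\begin{definition}
A \emph{symmetry} is a nonzero solution $(\alpha,\beta)(x,\lambda)$ of \eqref{eq:sym} that is polynomial in $\lambda$, smooth and $\ell$-periodic in $x$, and satisfies $\tr\alpha(0,\lambda)=0$.
\end{definition}

\begin{lemma}\label{l:closed}
Suppose that for each $j\ge j_0\ge1$ there is $p_j\in\R\setminus\frac L2\Z$ such that $h(p_j)$ has a multiple eigenvalue $\lambda_j$. Suppose also that the $\lambda_j$ are distinct and $\lambda_j=(jL/2)^2+O(1)$. Then a symmetry exists. If $j_0=1$, then $n_b$ is constant.
\end{lemma}

\begin{proof}
Define $\alpha,\beta$ by requiring
\[
\varphi(x+\ell)+\varphi(x-\ell)=\alpha(x,\lambda)\varphi(x)+\beta(x,\lambda)\varphi'(x)
\]
for all solutions $\varphi$, and then subtract $\frac12\tr\alpha(0,\lambda)I$ from $\alpha$. The pair is periodic in $x$, entire in $\lambda$, and solves \eqref{eq:sym}. At $\lambda_j$, two independent solutions have multiplier $e^{ip_j\ell}\ne\pm1$. Together with their complex conjugates they span all solutions. Hence $\alpha$ and $\beta$ vanish at $\lambda_j$.

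Let $\lambda=z^2$ and $A_0=\diag(a/2,-a/2)$. One iteration of the Volterra equation and an integration by parts give
\[
\alpha=\frac{\ell\sin\ell z}{z}A_0+O\big(|z|^{-2}e^{\ell|\im z|}\big),\qquad \beta=O\big(|z|^{-2}e^{\ell|\im z|}\big).
\]
Put $g(\lambda)=\prod_{j\ge j_0}(\lambda_j-\lambda)/(j\pi/\ell)^2$. On the circles $|z|=(j+\frac12)\pi/\ell$, comparison with the product for the sine gives $g=(C+o(1))\lambda^{1-j_0}z^{-1}\sin\ell z$ with $C\ne0$; see \cite[Appendix E]{PT}. On these circles the entire functions $\alpha/g$ and $\beta/g$ thus satisfy
\[
\alpha/g=\lambda^{j_0-1}(C'A_0+o(1)),\qquad \beta/g=o(|\lambda|^{j_0-1}),\qquad C'\ne0.
\]
So they are polynomials and form a symmetry. If $j_0=1$, they equal $C'A_0$ and $0$. Then \eqref{eq:sym} gives $[U,A_0]=0$, that is, $n_b'=0$.
\end{proof}

\begin{lemma}\label{l:top}
Under the hypotheses of Theorem~{\rm\ref{t:general}(c)}, a symmetry exists for at most countably many $\kappa$.
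\end{lemma}

\begin{proof}
Otherwise there is $d$ such that symmetries $\sum_{i\le d}(\alpha^{(i)},\beta^{(i)})\lambda^i$ exist for infinitely many $\kappa$. Equations \eqref{eq:sym} determine $\beta^{(d)},\alpha^{(d)},\beta^{(d-1)},\dots,\alpha^{(0)}$ successively, by integration, from their values at $x=0$. The result is linear in these values and polynomial in $\kappa$. Periodicity, the trace condition, and the one unused equation are linear conditions on the initial values, with coefficients in $\C[\kappa]$. The maximal minors of this system have infinitely many zeros, so they vanish identically. Hence there is a symmetry that is also polynomial in $\kappa$.

Write $\eps_b=\psi^2+v$. After a constant change of basis,
\[
U=\kappa^2(\psi^2+v)+2\kappa\psi'S+q_b\Pi,\qquad S=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad \Pi=\frac12\begin{pmatrix}1&1\\1&1\end{pmatrix}.
\]
Substitute $\lambda=\kappa^2(\rho+v)$ and expand
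\[
(\alpha,\kappa\beta)=\kappa^N(\alpha_0,\gamma_0)+\kappa^{N-1}(\alpha_1,\gamma_1)+\cdots,\qquad(\alpha_0,\gamma_0)\ne0.
\]
The coefficients are periodic in $x$ and polynomial in $\rho$. For large real $\rho$, let $r=\pm\sqrt{\rho-\psi^2}$, $Z=\alpha_0+ir\gamma_0$, and $W=\alpha_1+ir\gamma_1$. The two highest orders of \eqref{eq:sym} give, for either sign of $r$,
\begin{align}
Z'&=-\frac{i\psi'}{r}[S,Z],\label{eq:Z}\\
W'&=-\frac{i\psi'}{r}[S,W]-\frac{iq_b}{2r}[\Pi,Z]+R,\label{eq:W}
\end{align}
where $R=-\frac12\gamma_0''+\frac{i}{2r}\big(\alpha_0''+(4\psi'\gamma_0'+2\psi''\gamma_0)S\big)$.

We use the following observation twice. If $G_0,G_1$ are polynomials in $\rho$, and $G_0+rG_1$ is independent of $x$ for both signs of $r$, then $G_1=0$. Indeed, $(\rho-\psi^2)G_1^2$ is then independent of $x$. If it were nonzero, its only root of odd order would be $\psi(x)^2$, which is not constant.

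By \eqref{eq:Z}, the diagonal of $Z$ is independent of $x$. So the diagonal of $\alpha_0$ is independent of $x$, and the diagonals of $\gamma_0$ and $R$ vanish. Since $(r\pm i\psi)'=\pm i\psi'(r\pm i\psi)/r$, we also get
\[
Z_{12}=g_+(r-i\psi)^2,\qquad Z_{21}=g_-(r+i\psi)^2,
\]
with $g_\pm$ independent of $x$. The observation, applied to $Z_{12}(r+i\psi)^2$ and $Z_{21}(r-i\psi)^2$, shows that $g_\pm$ do not depend on the sign of $r$.

Put $J=\av{q_b(r^2-\psi^2)/r}$ and $Q=\av{q_b\psi}=\av{q\psi}\ne0$. The number $J$ is odd in $r$, and $|J|\sim a\sqrt\rho$ as $\rho\to\infty$. The mean of the $(1,1)$ entry of \eqref{eq:W} gives
\[
g_-(J+2iQ)=g_+(J-2iQ).
\]
Using both signs of $r$, we obtain $(g_+-g_-)J=(g_++g_-)Q=0$. Thus $g_\pm=0$.

It follows that $\gamma_0=0$ and, by the trace condition, $\alpha_0=g_0(\rho)S$. Now $R=0$, and the $(1,2)$ entry of \eqref{eq:W} becomes
\[
\big((r+i\psi)^2W_{12}\big)'=\frac{ig_0}{2}\,\frac{q_b(r+i\psi)^2}{r}.
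\]
Its mean gives $g_0(J+2iQ)=0$. Hence $(\alpha_0,\gamma_0)=0$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{t:general}}\label{s:proof}

Fix $\kappa>0$ and let $Y$ be an irreducible component of $F_\kappa/\Gamma^*$. It misses the real torus, which is a deformation retract of the Stein manifold $\C^3/\Gamma^*$. So the line bundle of $Y$ is trivial, and $Y$ is the reduced divisor of a periodic entire function $f=f_Y$. For distinct components $Y_1,\dots,Y_m$, the product $f_{Y_1}^2\cdots f_{Y_m}^2$ divides $\cD$.

Given a frame, set $\delta=c_0\min(\theta,a)$, where $c_0\le1/20$ is an absolute constant chosen in Claim~\ref{cl:slide}. Let $K$ be as in Lemma~\ref{l:row}. Call the frame \emph{flat} if \eqref{eq:small} holds and $L^2\ge\max(40a,1)$; in that case take $K=0$. Since $V$ is smooth, the frames of Lemma~\ref{l:frames} are flat when $L$ is large. In particular, the vectors $e_1$ of flat frames are dense in the unit sphere.

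For a flat frame, put $j_0=1$ and $p_0=0$. Otherwise, let $j_0$ be large, with $j_0L^2\ge40a$ and $j_0L\ge1$, and put $p_0=(j_0-\frac12)L/2$. Constants may depend on the frame unless stated otherwise.

\subsection{Zeros with large imaginary part}
We use the coordinates
\[
k=\big(i\sqrt{u^2+\lambda},\,u,\,p\big),\qquad u\in\R,\qquad \tau=\im k_1,
\]
so that $X_0=-\lambda$ and $\im X_c=2\tau c_1-\im\lambda$. Suppose $|\im\lambda|\le\theta/4$, $\re\lambda$ is bounded below, and $\tau$ is large. Then for $c\notin\Z b$,
\begin{equation}\label{eq:rows}
|\im X_c|\ge\theta/3\qquad\text{or}\qquad\re X_c\ge\tau^2.
\end{equation}
The first inequality follows from \eqref{eq:dioph} when $|c_\perp|\le3\tau$, and the second holds otherwise.

Let $p$ be real. Since $\bh$ is self-adjoint, \eqref{eq:rows} bounds the inverses of all rows with $c\notin\Z b$. Lemma~\ref{l:average} and the argument principle for operator functions \cite{GS} give the following counting principle.
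\begin{enumerate}
\item[($*$)] Let $\Omega$ be a disc or rectangle in this range of $\lambda$, whose boundary keeps a fixed positive distance from the spectrum of $\bh(p)$. For large $\tau$, the number of zeros of $\lambda\mapsto\cD$ in $\Omega$ equals the number of eigenvalues of $\bh(p)$ there, and there are no zeros on $\partial\Omega$.
\end{enumerate}

Conversely, let $k\in Y$ with $k_2,k_3$ real and $\tau$ large. By Lemma~\ref{l:average}, some row has spectrum within $\delta$ of zero. After translating $k$, this is the row $c=0$, and by \eqref{eq:rows} it is the only one. Such points of $Y$ are therefore represented uniquely by triples $(u,\,p\bmod L,\,\lambda)$ with $\lambda$ within $\delta$ of the spectrum of $\bh(p)$. If $|\lambda|\ge K$, Lemmas~\ref{l:average} and~\ref{l:row} show that $\lambda$ is at distance less than $\delta$ from one of the \emph{model values} $(p+jL)^2+a_i$. By the homotopy in Lemma~\ref{l:row}, the eigenvalues of each block of $\bh(p)$ in this range may be counted by counting its model values.

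For $j\ne0$, put
\[
s_j(p)=p^2-(p-jL)^2.
\]
Call a real $p$ \emph{regular} if $\dist(s_j(p),\{0,\pm a\})\ge a/3$ for all $j\ne0$. The other $p$ lie within $O(1/|j|)$ of some $jL/2$. If $j\ge j_0$ and $P=jL$, then
\begin{equation}\label{eq:other}
p=\frac P2+\frac{s}{2P},\quad |s|\le4a\quad\Longrightarrow\quad s_j(p)=s,\quad |s_l(p)|\ge\frac{PL}4\ge10a\quad(l\ne0,j).
\end{equation}
Negative $j$ are treated symmetrically.

Suppose $p$ is regular, $|p|\ge p_0$, and $u^2+p^2$ is large. By ($*$), the disc
\[
\Omega_i(p)=\{\lambda:|\lambda-p^2-a_i|<\delta\},\qquad i=1,2,
\]
contains exactly three zeros of $\cD$. Let $m_i^Y(u,p)$ be the number of zeros of $f_Y$ in it. These numbers are locally constant, and because each $f_Y$ enters $\cD$ squared,
\begin{equation}\label{eq:one}
\sum_Ym_i^Y(u,p)\le1.
\end{equation}

\begin{claim}\label{cl:slide}
The number $m_i^Y(u,p)$ is constant for $p\ge p_0$, and constant for $p\le-p_0$.
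\end{claim}

\begin{proof}
We may increase $|u|$ freely, and for large $|p|$ we may change the sign of $u$. So it suffices to fix $j\ge j_0$ and connect the four regular intervals near $P/2=jL/2$ when $|u|$ is large. We take $u>0$ and let the parameter $s$ in \eqref{eq:other} range over
\[
|\re s|\le3a,\qquad0\le\im s\le5\delta.
\]
For such $s$ and $\lambda\in\partial\Omega_i(p)$, we have $|\im\lambda|\le\theta/4$.

Call $c\notin\Z b$ \emph{resonant} at $s$ if $\dist(\sigma_c,\{-a_1,-a_2\})<\delta$ for some $\lambda\in\partial\Omega_i(p)$. Then $|c|\le3u$ and $c_1=O(1)$. Since $k_1=iu+O(1/u)$, for large $u$ we get
\begin{equation}\label{eq:res}
\big|2iuc_1+2uc_2+Pc_3+c^2+sc_3/P-a'\big|\le3\delta\quad\text{for some }a'\in\{0,\pm a\}.
\end{equation}
By \eqref{eq:dioph}, $2u|c_1|\ge2\theta/3$. So the imaginary part of \eqref{eq:res} gives
\begin{equation}\label{eq:im}
|c_3|\ge\frac{\theta P}{15\delta}\ge P,\qquad |c_1|\le\frac{4\delta|c_3|}{uP},
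\end{equation}
and the real part gives
\begin{equation}\label{eq:re}
\big|c_1^2+(u+c_2)^2+(P/2+c_3)^2-u^2-P^2/4\big|\le5a|c_3|/P.
\end{equation}
Moreover, \eqref{eq:res} confines $s$ to three discs of radius $3\delta P/|c_3|$.

Let us count the $c$ with $T\le|c_3|<2T$ that are resonant at some $s$; the constants $C$ in this count are absolute. By \eqref{eq:im} and \eqref{eq:re}, $c_\perp$ lies in one of two rectangles of width $C\delta T/(uP)$ in the $e_1$ direction and diameter $CT^2/u$. By \eqref{eq:dioph}, distinct values of $c_\perp$ in one rectangle have first coordinates at least $\theta u/(CT^2)$ apart. For each $c_\perp$, \eqref{eq:re} allows at most four values of $c_3$, since $PL\ge40a$. Summing over dyadic $T$ between $\theta P/(15\delta)$ and $3u$, we find that the diameters of all the discs add up to at most
\[
C\sum_T\frac{\delta P}{T}\Big(1+\frac{\delta T^3}{\theta u^2P}\Big)\le\frac{C\delta^2}{\theta}.
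\]
Choose $c_0$ so that this is less than $\delta$.

We can then find a horizontal segment at a height in $[4\delta,5\delta]$, and four vertical segments joining it to the intervals $\pm[a/3,2a/3]$ and $\pm[2a,3a]$, that avoid all the discs. On these segments, every $c\in\Gamma^*$ satisfies $\dist(\sigma_c,\{-a_1,-a_2\})\ge\delta$ for $\lambda\in\partial\Omega_i(p)$. For $c\in\Z b$ this follows from \eqref{eq:other} and $\dist(s,\{0,\pm a\})\ge2\delta$.

Lemma~\ref{l:row} now bounds the inverses of the rows with $|X_c|\ge K$, which include $c=0$. Other rows occur only if the frame is not flat. They have bounded $X_c$ and $|\im X_c|\ge\theta/3$. Since $|\im p|\le3\delta/P$ is small for large $j_0$, they are small relatively bounded perturbations of the rows at $\re p$, and their inverses are bounded as well. By Lemma~\ref{l:average}, $\cD\ne0$ on $\partial\Omega_i(p)$ along all five segments. So the number of zeros of $f$ in $\Omega_i(p)$ is constant along them.
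\end{proof}

We say that $Y$ \emph{contains sheet $i$} in the given frame if one of the two constants in Claim~\ref{cl:slide} equals one. In a flat frame the two constants agree, because $p=0$ is regular.

\subsection{Every component contains a sheet}
Let $N(y)$ be the mean of $\log|f(x+iy)|$ over $x\in\R^3/\Gamma^*$. This is the Ronkin function of $f$; it is finite and convex on $\R^3$.

\begin{claim}\label{cl:ronkin}
In any frame, the following hold as $T\to\infty$.
\begin{enumerate}
\item $N(Te_1)=O(T^3)$.
\item If $Y$ contains a sheet, then $\liminf T^{-3}N(Te_1)\ge c_\Gamma$, where $c_\Gamma>0$ depends only on $\Gamma$.
\item If $Y$ contains no sheet, then $N(Te_1)=O(T^2)$. If moreover the frame is flat, then $N(Te_1)=O(T)$.
\end{enumerate}
\end{claim}

\begin{proof}
Fix a large $\tau_0$. Let $\#(u,p,T)$ count the triples $(u,p,\lambda)$ that represent zeros of $f$ with $\tau_0<\tau\le T$. Average the Laplacian of $\zeta\mapsto\log|f(x+\zeta e_1)|$ over $x$. This gives, for the right derivative,
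\begin{equation}\label{eq:jensen}
\frac{d}{dT}N(Te_1)=\text{const}+\frac{2\pi}{|\R^3/\Gamma^*|}\int_\R\int_0^L\#(u,p,T)\,dp\,du.
\end{equation}
The triples counted have $|u|\le T+C$ and $\re\lambda\le T^2$. The operator $\bh(p)$ has boundedly many eigenvalues in each unit interval, and $O(T)$ eigenvalues below $T^2+1$. By ($*$), $\#(u,p,T)=O(T)$. This proves (1).

A sheet contributes a zero with $\tau=\sqrt{u^2+p^2}+o(1)$ for each large $(u,p)$ in a half-plane with $p$ regular. These zeros are distinct modulo $\Gamma^*$, and the regular $p$ have density one. So the integral in \eqref{eq:jensen} is at least $(\pi/2-o(1))T^2$, which proves (2).

Now suppose $Y$ contains no sheet. Consider a zero $(u,p,\lambda)$ of $f$ with $\tau$ large and, if the frame is not flat, with $\re\lambda$ large. Translating $p$, we may assume $\lambda\in\Omega_i(p)$. Then $p$ is not regular, so $|s_j(p)|\le2a$ for some $j$. Consider the rectangle
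\[
|\re\lambda-(jL/2)^2-a_1|<4a,\qquad|\im\lambda|<\delta.
\]
By \eqref{eq:other}, its boundary stays at distance at least $\delta$ from all model values while $s_j(p)$ moves through $[-2a,2a]$. So the number of zeros of $f$ in it does not change. At $s_j(p)=2a$ both $p$ and $p-jL$ are regular, and this number is zero. Hence no such zero exists.

Consequently, for large $\tau_0$, the count $\#(u,p,T)$ is bounded, and it vanishes if the frame is flat. This proves (3).
\end{proof}

\begin{claim}\label{cl:sheet}
The component $Y$ contains a sheet in every frame.
\end{claim}

\begin{proof}
The function $N_\infty(y)=\limsup_{T\to\infty}T^{-3}N(Ty)$ is nonnegative, homogeneous, and convex. By Claim~\ref{cl:ronkin} it is finite, and hence continuous. On a dense subset of the unit sphere its values lie in $\{0\}\cup[c_\Gamma,\infty)$. So either $N_\infty\ge c_\Gamma$ on the sphere, or $N_\infty=0$. In the first case Claim~\ref{cl:ronkin}(3) finishes the proof.

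In the second case $Y$ contains no sheet in any flat frame. By convexity $N(y)\le C(1+|y|)$, so $N$ is Lipschitz. Identify $\C^3/\Gamma^*$ with $(\C\setminus\{0\})^3$. By Jensen's formula, the number of zeros of $f$ in one coordinate, averaged over the arguments of the other two, is uniformly bounded. Thus $Y$ has finite volume in $(\mathbb P^1)^3$. Bishop's theorem \cite{Bi} states that a pure-dimensional analytic set of finite volume in the complement of an analytic set has analytic closure. By Chow's theorem, $Y$ is therefore the zero set of a Laurent polynomial $\sum_{\gamma\in\Gamma}f_\gamma e^{i\gamma\cdot k}$ that is not a monomial.

Pick an edge of its Newton polytope. Choose orthonormal coordinates with the third axis parallel to this edge, such that $\gamma_1$ attains its minimum over the polytope exactly on the edge. The terms on the edge add up to an exponential times a function of $k_3$ with a zero $z$. For $\im(k_1,k_2)=(\tau,0)$, the other terms are exponentially smaller. By Rouch\'e's theorem, for every $(x_1,x_2)\in\R^2$ there is a point $(x_1+i\tau,x_2,k_3)\in Y$ with $k_3-z$ exponentially small in $\tau$. By Lemma~\ref{l:thomas}, we can choose this point so that $\inf_c|\sigma_c|>\|V\|_\infty$. Then $\cH(k)$ is invertible, a contradiction.
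\end{proof}

Apply Claim~\ref{cl:sheet} and \eqref{eq:one} in a flat frame. Each component contains a sheet, and each of the two sheets lies in at most one component. This proves part (a).

\subsection{Two components force exact crossings}
Assume now that there are two components. The map $k\mapsto-\bar k$ sends $(u,p,\lambda)$ to $(-u,-p,\bar\lambda)$. It preserves each sheet of a flat frame, so it preserves each component. Hence the two constants in Claim~\ref{cl:slide} agree in every frame. By Claim~\ref{cl:sheet} and \eqref{eq:one}, each component contains exactly one sheet in every frame.

\begin{claim}\label{cl:cross}
In every frame, the hypotheses of Lemma~{\rm\ref{l:closed}} hold with the above $j_0$.
\end{claim}

\begin{proof}
Let $Y$ contain sheet $1$, fix $j\ge j_0$, and let $s\in[a/2,2a]$ in \eqref{eq:other}. Put $w=(p-P)^2+a_1$. The model values near $P^2/4+a_1$ are $w$, $w+s$, $w+a$, and $w+s+a$. The middle two stay at distance at least $a/2$ from the outer two. They correspond to eigenvalues $\mu_-(s)\le\mu_+(s)$ of $h(p)$ and to one eigenvalue of each scalar block. The two scalar eigenvalues are analytic in $s$ and differ at $s=2a$, so they coincide for only finitely many $s$.

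Suppose $\mu_-<\mu_+$ throughout. Choose a small $\eta>0$ such that, for every $s$, the circle $|\lambda-\mu_-(s)|=\eta$ contains no multiple eigenvalue of $\bh(p)$. Zeros of $f$ are multiple zeros of $\cD$. By ($*$), as $u\to\infty$ they can accumulate only at multiple eigenvalues of $\bh(p)$. So for large $u$, the function $f$ has no zeros on these circles, and the number of its zeros inside is independent of $s$.

At $s=a/2$, the function $f$ has a zero in $\Omega_1(p)$, and $\mu_-$ is the only multiple eigenvalue there. So this number is positive. At $s=2a$, however, $\mu_-\in\Omega_2(p-P)$. Thus $Y$ also contains sheet $2$, which is impossible.

Hence $\mu_-(s)=\mu_+(s)$ for some $s\in[a/2,2a]$. This gives $p_j\notin\frac L2\Z$ and a multiple eigenvalue $\lambda_j$ within $4a$ of $(jL/2)^2+a_1$. The $\lambda_j$ are distinct because $j_0L^2\ge40a$.
\end{proof}

Every sufficiently long primitive $b$ has a flat frame, for which $j_0=1$. By Claim~\ref{cl:cross} and Lemma~\ref{l:closed}, $n_b$ is constant for all such $b$. So $\cL$ is finite, which proves (b).

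For the vector $b$ in (c), the same two results produce a symmetry whenever there are two components. Lemma~\ref{l:top} then proves (c). \qed

\section{Floquet Theory for the Maxwell System}\label{s:floquet}

For $\kappa\in\C\setminus\{0\}$, let $F_\kappa=\{k:(k,i\kappa)\in B\}$.

\begin{prop}\label{p:double}
The set $B$ is an analytic hypersurface, and $\omega$ is nonconstant on each of its components. For $\kappa>0$, $F_\kappa$ is a double hypersurface.
\end{prop}

\begin{proof}
Write $\nabla_k=\nabla+ik$. The set $B$ is the locus where the bilinear form
\[
\int_{\R^3/\Gamma}(\nabla_k\times E)\cdot(\nabla_{-k}\times\widetilde E)-\omega^2\eps\,E\cdot\widetilde E
\]
on the periodic space $H(\curl)$ has a kernel. Fourier series show that, up to finite dimensions, $H(\curl)$ is the direct sum of the divergence-free $H^1$ fields and $\nabla_{\pm k}H^1$. In these splittings the form is a compact perturbation of the direct sum of the Dirichlet form and $-\omega^2\int\eps\nabla\phi\cdot\nabla\widetilde\phi$. It thus defines a holomorphic family of Fredholm operators of index zero, and $B$ is locally the zero set of one holomorphic function.

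Transposition shows that $F_\kappa=-F_\kappa$. For $\kappa>0$, complex conjugation gives invariance under $k\mapsto-\bar k$, and the choice $\widetilde E=\bar E$ shows that $F_\kappa$ has no real points.

With $\omega=i\kappa$, the system \eqref{eq:maxwell} reads $\curl E=-\kappa H$, $\curl H=\kappa\eps E$. It implies $\dv H=\dv(\eps E)=0$. For $G=nE$ and $g=\nabla\log n$, we obtain
\[
\curl G=g\times G-\kappa nH,\qquad\dv G=-g\cdot G.
\]
The identity $-\Delta=\curl\curl-\nabla\dv$ then gives
\begin{align*}
-\Delta G+(q+\kappa^2\eps-2\nabla^2\log n)G+2\kappa\nabla n\times H&=0,\\
-\Delta H+\kappa^2\eps H-2\kappa\nabla n\times G&=0.
\end{align*}
So $w=(nE,H)$ solves $(-\Delta+V)w=0$, with $V$ as in \eqref{eq:V}, and $\cD=0$ on $F_\kappa$. This computation is valid for complex $\kappa$. Hence Lemma~\ref{l:thomas} shows that $F_\kappa\ne\C^3$ for every $\kappa$, which proves the first assertion.

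It remains to show that $\nabla\cD(k)=0$ for $k\in F_\kappa$. This is automatic if $\dim\ker\cH(k)\ge2$. Otherwise, let $w_\pm=(nE_\pm,H_\pm)$ come from solutions with quasimomenta $\pm k$. Their periodic parts span the kernels of $\cH(k)$ and of its transpose $\cH(-k)$. So $\partial_j\cD(k)$ is a multiple of
\[
I_j=\int_{\R^3/\Gamma}w_-\cdot\partial_jw_+-w_+\cdot\partial_jw_-.
\]
If $\dv X=0$, and $X$ and $X'$ have opposite quasimomenta, then $\int X\cdot\partial_jX'=\int(X\times\curl X')_j$. Taking $X=\eps E_\mp$ and $X=H_\mp$, we find
\[
I=-\kappa\int\eps(E_-\times H_+-E_+\times H_-)+\kappa\int\eps(H_-\times E_+-H_+\times E_-)=0.\qedhere
\]
\end{proof}

\begin{prop}\label{p:slice}
If $B/\Gamma^*$ has at least $m$ components, then so does $F_\kappa/\Gamma^*$ for almost every $\kappa>0$.
\end{prop}

\begin{proof}
Two components meet in a set of dimension at most two. Their fibers over $\omega$ therefore share a hypersurface for only countably many $\omega$. It remains to show that each component has a nonempty fiber over almost every $i\kappa$.

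Let $B'\subset B$ be the preimage of a component. Its complement is pseudoconvex. Hence the function
\[
\omega\mapsto-\log\inf\{|k|:(k,\omega)\in B'\}
\]
is subharmonic on the connected set where $(0,\omega)\notin B'$; the omitted values of $\omega$ are isolated. The function is not identically $-\infty$, since $\omega$ is nonconstant on each component of $B'$. So it equals $-\infty$ only on a polar set, and a polar set meets the imaginary axis in a null set.
\end{proof}

\section{Proof of Theorem~\ref{t:main} and Examples}\label{s:examples}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $\eps$ is constant, then $B$ is the union of the translates of the irreducible quadric $k^2=\eps\omega^2$. Assume from now on that $\eps$ is nonconstant. By Propositions~\ref{p:double} and~\ref{p:slice}, Theorem~\ref{t:general} shows that $B/\Gamma^*$ has at most two components. It has only one under the hypotheses of part (b) or part (c). This settles the case of infinite $\cL$.

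Suppose $\cL=\{\R b_1,\dots,\R b_m\}$, with $m\ge2$ and no three lines coplanar. Then $\sum_jn_{b_j}=n+(m-1)\av n$. Since $\av{qn}=\av{\Delta n}=0$, we obtain
\begin{equation}\label{eq:sum}
\sum_{j=1}^m\av{q\,n_{b_j}}=(m-1)\av n\,a>0.
\end{equation}
Choose $b=b_j$ with $\av{q\,n_b}\ne0$. The function $\eps_b-n_b^2$ is the planar average of $(n-n_b)^2$. It is constant, because two vectors on the other lines cannot add up to a nonzero multiple of $b$. So part (c) applies with $\psi=n_b$, and $B/\Gamma^*$ is irreducible.

Finally, let $\eps=\eps(x_3)$ be layered, with $e_3$ parallel to the primitive vector $b$. Seek solutions in which $E$, respectively $H/n$, equals $\phi(x_3)e^{ik_\perp\cdot x}\,e_3\times k_\perp$. This leads to Hill's equation at energy $\lambda=-k_\perp^2$, with potential $-\omega^2\eps$, respectively $-\omega^2\eps+n(1/n)''$. Let $\Delta_1(\lambda,\omega)$ and $\Delta_2(\lambda,\omega)$ be the two discriminants. The means of the potentials differ by $a>0$, so $\Delta_1\not\equiv\Delta_2$. Both hypersurfaces
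\[
Z_i=\{(k,\omega):\Delta_i(-k_\perp^2,\omega)=2\cos\ell k_3\}
\]
lie in $B$, and their components are invariant under rotations about $\R b$.

If $B/\Gamma^*$ were irreducible, a component $Z$ of $Z_2$ would be the translate, by some $c\in\Gamma^*$, of a component of $Z_1$. If $c\notin\Z b$, then $Z$ is invariant under rotations about two distinct parallel axes, and hence under all translations of $k_\perp$. This is impossible, since $\Delta_2$ is nonconstant in $\lambda$. If $c\in\Z b$, then $Z\subset Z_1\cap Z_2$, which forces $\Delta_1\equiv\Delta_2$. So there are exactly two components.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:incl}]
Write $n$ as a constant plus the disjointly supported translates of some $g\in C_c^\infty(\R^3)$. If $\cL$ is finite, there is a nonzero polynomial $Q$ that vanishes at $0$ and on all lines of $\cL$. Then $Q(D)n=0$, so $Q(D)g=0$, and the Fourier transform gives $g=0$. Thus either $\cL$ is infinite or $\eps$ is constant.
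\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sep}]
Here $\cL$ consists of two or three coordinate axes, so Theorem~\ref{t:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:honey}]
We may assume $t\ne0$. Let $b$ be a primitive vector parallel to $b_1$. Then $n_b=n_0+t\cos(b_1\cdot x)$ and
\[
\eps_b=n_b^2+t^2\cos(b_1\cdot x)+\text{const}=\psi^2+\text{const},\qquad\psi=n_b+t/2.
\]
The identity \eqref{eq:sum} holds for any finite $\cL$, and here its three terms are equal by symmetry. Hence $\av{q\psi}=a(2n_0/3+t/2)$. This is positive, because $n(0)=n_0+3t>0$ and $n_0>0$. Theorem~\ref{t:general}(c) and Propositions~\ref{p:double} and~\ref{p:slice} complete the proof.
\end{proof}

\end{document}
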